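# Smaller stretch for decremental all-pairs shortest paths against an adaptive adversary

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study approximate all-pairs shortest paths in weighted undirected graphs under edge deletions, with total update time $m^{1+1/k}$. The best known stretch against an adaptive adversary is $2^{\mathrm{poly}(k)}$. We obtain stretch $2^{O(k\log k)}$ deterministically, with path reporting. With randomization we obtain stretch $O(k^4\log k)$ for distance queries, against an adversary that sees the entire state of the algorithm.

## 1. Introduction

The input is an undirected graph with $m$ edges, no isolated vertices, and lengths in $[1,L]$. Edges are deleted online. An algorithm has *stretch* $\sigma$ if it answers a query $(x,y)$ with a value, or a path of length, between $d(x,y)$ and $\sigma\,d(x,y)$. As in [Chu21], reported paths may repeat vertices. We work on a word RAM in which a length fits in $O(1)$ words.

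**Previous results.** For total update time $m^{1+O(1/k)}$ and polynomially bounded lengths, the following deterministic bounds are known.

| Reference | Stretch |
|---|---|
| Chuzhoy [Chu21], for $k=O(\log\log m)$ | $(\log m)^{2^{O(k)}}$ |
| Chuzhoy and Zhang [CZ23] | $(\log\log m)^{2^{O(k^3)}}$ |
| Haeupler, Long and Saranurak [HLS24] | $2^{\mathrm{poly}(k)}$ |

Bernstein, Probst Gutenberg and Saranurak [BGS21] obtain stretch $m^{o(1)}$ in time $m^{1+o(1)}$. To our knowledge, [HLS24] is the best bound against an adaptive adversary, even for randomized algorithms that answer only distance queries. Against an *oblivious* adversary, Chechik [Che18] achieves stretch $O(k)$. Haeupler, Long, Roeyskoe and Saranurak [HLRS26] recently reduced $2^{\mathrm{poly}(k)}$ to $\mathrm{poly}(k)$ for sensitivity oracles. That result handles a single batch of failures after polynomial preprocessing.

**New results.**

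**Theorem 1.** For every integer $2\le k\le(\log m)^{1/6}$ there is a deterministic decremental algorithm with stretch $k^{O(k)}$ and total update time $O(m^{1+1/k}\log 2L)$. It answers a distance query in time $O(\log\log(mL))$, and reports a corresponding path $P$ in additional time $O(k^3|P|)$.

**Theorem 2.** For every integer $2\le k\le(\log m)^{1/3}$ and $L\le 2^m$ there is a randomized decremental distance oracle with stretch $O(k^4\log k)$, total update time $O(m^{1+1/k}\log 2L)$, and query time $O(\log\log(mL))$. With probability $1-m^{-\omega(1)}$ these guarantees hold throughout the execution. This is true even if the adversary sees the whole state, including all past random bits.

Theorem 1 improves the stretch of [Chu21] and, in the decremental setting, that of [HLS24]. Theorem 2 improves the dependence on $k$ exponentially, but does not report paths. Unlike [HLS24], we do not handle insertions or give worst-case update bounds.

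**Approach and credit.** Sections 3–5 reduce the problem to a matching game. The reduction adapts the robust cores, congestion balancing and layered emulators of [BGS21], the monotone Even–Shiloach trees of [HKN16], and the recursive ball cutting of [Chu21]. We arrange it to lose only a factor $\mathrm{poly}(k)$ in stretch.

Section 6 wins the game deterministically. It uses ideas from the distanced matching game [Chu23], the recursion of [CGL+20], and parallel-greedy graphs [HHT23, BHHT25]. Our robust core calls itself directly and loses only $\mathrm{poly}(k)$ per level.

Section 7 wins the game with randomization and no recursion. Its entropy potential follows [KKOV07, HHG25]. The main new ingredients are a random-walk test (Lemma 13) and a pruning procedure (Lemma 15) that needs no explicit routing.

We use two algorithms as black boxes.

- An Even–Shiloach tree [ES81] maintains exact distances up to $\rho$, and shortest paths, from a shrinking source set in a decremental graph of size $s$ with positive integer weights. Its total time is $O(s\rho\log s)$.
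- A static dictionary on $s$ keys with constant lookup time can be built deterministically in time $O(s\log s)$ [HMP01].

## 2. Setup

Put $p=k^2$ in the deterministic version and $p=k$ in the randomized version. Let $n\le3m$ be the number of vertices plus edges of the input. Let $g$ be the least power of two with $g^p\ge n$, and put
$$\epsilon=\frac1{3p+3},\qquad \zeta=g^{-30}.$$

We prove the theorems with time $m^{1+O(1/k)}\log 2L$ whenever $p=O(\log^{1/3}n)$. Replacing $k$ by a constant multiple gives the stated form. We may assume that $n$ is large. Then $2^{\Omega(\log^{2/3}n)}\le g\le2n^{1/p}$, so $g$ exceeds every fixed polynomial in $p$ and $\log n$. Exponents in $g^{O(1)}$ are absolute constants, and $\log$ has base 2.

**Networks.** A *network* is a bipartite graph between *sites* and *hubs*, with positive edge weights. A *hop* is a two-edge path between distinct sites. Walks between sites are sequences of hops. For a set $X$ of sites, $H[X]$ consists of $X$, its incident edges, and the adjacent hubs.

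The *subdivision* of a graph $F$ with positive integer lengths is the following network.

- Each vertex $x$ becomes a hub, with a *pendant* site $\hat x$ attached by an edge of weight 1.
- Each edge $xy$ becomes a site, joined to $x$ and to $y$ by edges whose weight is the length of $xy$. Deleting $xy$ deletes both.

For $x\ne y$ we have $d(\hat x,\hat y)=2d_F(x,y)+2$. A walk from $\hat x$ to $\hat y$ with $h$ hops and weight $w$ gives an $x$–$y$ walk in $F$ of length at most $w$ with at least $h/2$ edges. Indeed, each visit to an edge site traverses that edge either once or there and back, and no hop joins two pendant sites.

From now on, $G$ is a decremental subdivision. We write $d$ and $d_X$ for distances in $G$ and $G[X]$. The corresponding balls, $\mathrm{ball}(v,R)$ and $\mathrm{ball}_X(v,R)$, contain only sites. Sites have degree at most two. So, with adjacency lists sorted by weight, Dijkstra's algorithm finds the $s$ nearest sites in time $O(s\log n)$.

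After a deletion, each data structure is updated only after those on which it depends.

**Proposition 3.** Let $G$ have $n$ sites, and let $D=6n$. In total time $n^{1+O(1/k)}$ one can maintain a structure that classifies any pair of sites as *near* or *far* in constant time. Pairs at distance at most $D$ are near, and near pairs are at distance at most $\sigma D$.

- Deterministically, $\sigma=k^{O(k)}$. For a near pair, a walk of weight at most $\sigma D$ is reported in time $O(k^3)$ per hop.
- With randomization, $\sigma=O(k^4\log k)$, and the failure probability is $n^{-\omega(1)}$.

*Proof of Theorems 1 and 2.* For each $T=2^j$ with $0\le j\le\lceil\log(nL)\rceil$, delete the edges longer than $T$ and replace each remaining length $w$ by $\lceil nw/T\rceil$. Apply Proposition 3 to the subdivision.

If two vertices are at distance at most $T$, their pendant sites are at distance at most $4n+2\le D$. A near pair has original distance at most $6\sigma T$.

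If the largest scale answers far, the two vertices are disconnected. Otherwise regard $j=-1$ as far. Binary search finds a scale $j$ that answers near while $j-1$ answers far; this does not require monotone answers. The distance then lies in $[2^{j-1},6\sigma2^j]$. Return the upper bound, or the walk from scale $j$. In the randomized version, take a union bound over the scales. ∎

## 3. Emulators, labels and robust cores

### Emulators

A *$(\lambda,\Lambda,\gamma)$-emulator* of $G$ is a dynamic network $H$ on the same sites. Its *unit* is $q=\epsilon\lambda$. We require $\gamma\ge1$, $\gamma^+:=\gamma+3\epsilon\le2$, and the following.

- **(E1)** All weights are multiples of $q$. The network contains a copy of the current $G$, with weights rounded up to multiples of $q$. Every other hub is inserted together with all its edges. Existing edges are only deleted or made heavier. In total, at most $g^{37}$ insertions, deletions and weight changes occur at each site.
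- **(E2)** Every hop between $u$ and $v$ has weight at least $d(u,v)$.
- **(E3)** At all times, each site $u$ has some $R\in[\lambda,\Lambda]$ such that every site $v\ne u$ with $d(u,v)\le R$ is joined to $u$ by a hop of weight at most $\gamma d(u,v)+\epsilon R$.

Distinct sites are at distance at least 2. Taking $R=1$ shows that $G$ is a $(1,\Lambda,1)$-emulator of itself for every $\Lambda\ge1$.

Let $\pi$ be a path of $G$ between sites, of weight $|\pi|$. Measuring from its start, each hop occupies an interval $(s,s']$. The *waypoints* of $\pi$ are its ends, together with the ends of every hop whose interval contains a multiple of $q$. There are at most $2|\pi|/q+2$ waypoints, and they do not depend on time. Consecutive waypoints are either joined by one hop of $\pi$ or less than $q$ apart.

**Lemma 4.** Let $\pi$ be a path of the current $G$ ending at $v$, and let $u\ne v$ be a waypoint. Some later waypoint $u'$ can be reached from $u$ by at most one hop of $H$ followed by at most one hop of the copy of $G$, visiting only waypoints. The weight is at most $\gamma^+|\pi[u,u']|$, plus $\Lambda$ if $u'=v$.

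Consequently, the ends of $\pi$ are joined by a walk in $H$ of weight at most $2|\pi|+\Lambda$ whose sites are all waypoints.

*Proof.* Take $R$ from (E3), and let $u''$ be the last waypoint with $|\pi[u,u'']|\le R$. If $u''\ne u$, go to $u''$ by the hop from (E3). There are three cases.

- If $u''=v$, we are done.
- Otherwise, suppose the next waypoint $u'$ is one hop of $\pi$ after $u''$. Take that hop. Then $|\pi[u,u']|>R$, and the additive error is at most $\epsilon R+2q\le3\epsilon R$.
- In the remaining case $|\pi[u,u'']|>R-q\ge R/2$, and $u'=u''$ works.

Iterating gives the last assertion. ∎

**Lemma 5 (labels).** Fix a set $X$ of sites, a shrinking set $S\subseteq X$, and a depth $\rho\le qg^{O(1)}$. In total time $|X|g^{O(1)}$ one can maintain nondecreasing labels $\ell_S$ on $X$, equal to zero on $S$, such that:

1. $\ell_S(u)\le\ell_S(v)+\gamma^+d_X(u,v)+\Lambda$ for all $u,v\in X$;
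2. if $\ell_S(u)\le\rho$, parent pointers give a path in $H[X]$ from $u$ to $S$ of weight at most $\ell_S(u)$.

*Proof.* Every site and hub of $H[X]$ starts with label 0. Whenever a node $x\notin S$ has $\ell(x)\le\rho$ and $\ell(x)<\ell(y)+w(x,y)$ for all neighbors $y$, add $q$ to $\ell(x)$.

When this ends, every $x\notin S$ with label at most $\rho$ has a parent $y$ with $\ell(x)\ge\ell(y)+w(x,y)$. This proves (2). Each node is raised at most $\rho/q+1$ times. Keeping a heap of neighbors at each node gives the time bound, by (E1).

All quantities are multiples of $q$. Hence, just after $x$ is raised, every neighbor $y$ satisfies
$$\ell(x)\le\ell(y)+w(x,y).\tag{$*$}$$
If $x$ is a hub, or $xy$ belongs to the copy of $G$, then $(*)$ holds at all times. This is because the edge was present when $\ell(x)$ was initialized to 0, and the right side never decreases.

We prove (1) by induction on the raises. Its right side never decreases, so consider the moment just after a site $u\ne v$ is raised. Apply Lemma 4 to a shortest $u$–$v$ path in $G[X]$. Inequality $(*)$ holds along every edge of the resulting walk from $u$ to $u'$. Summing, and using the induction hypothesis for $u'$ if $u'\ne v$, proves (1). ∎

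### Robust cores

The next proposition is proved in Sections 5–7.

**Proposition 6.** Let $H$ be an emulator, and let $\Lambda\le r\le qg^{37}$. Let $B\subseteq X$ be sets of sites with $|X|\le g^3|B|$ and $|B|\le g^p$. Suppose that currently $d_X(u,v)\le2r$ for all $u,v\in B$. There is a procedure that maintains a shrinking *core* $K$, initially $B$, until it *stops*. It satisfies:

- **(C1)** Until it stops, $|K|\ge|B|/2$, and any two sites of $K$ are joined by a walk in $H$ of weight at most $\alpha r$.
- **(C2)** When it stops, at least $\zeta|B|^2$ ordered pairs of $B$ have $d_X>2r$.
- **(C3)** Its total time is at most $\tau|B|$.

Deterministically, $\alpha=k^{O(k)}$ and $\tau=g^{O(k)}$, and the walk in (C1) is reported in time $O(k)$ per hop. With randomization, $\alpha=O(p^3)$ and $\tau=g^{O(1)}$, and the failure probability is $n^{-\omega(1)}$.

**Lemma 7.** Suppose cores with the same $X$ and $r$ are started on sets of size at least $|X|/g$. Suppose each such set is disjoint from those of these cores that are running when it starts. Then at most $g^{34}$ cores are started.

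*Proof.* Running cores are disjoint and have size at least $|X|/(2g)$. So at most $2g$ run at once.

A stopped core charges the at least $\zeta|X|^2/g^2$ pairs in (C2). The distance of a given pair passes $2r$ at a single deletion, and every core charging that pair was running just before that deletion. Thus each pair is charged at most $2g$ times, and at most $2g^3/\zeta=2g^{33}$ cores stop. ∎

## 4. Proof of Proposition 3

### Building the emulators

**Lemma 8.** Let $H$ be a $(\lambda,g\lambda,\gamma)$-emulator with $\gamma+6\epsilon\le2$. In time $n\tau g^{O(1)}$ one can maintain a $(g\lambda,g^2\lambda,\gamma^+)$-emulator $H'$.

In the deterministic version, every hop of $H'$ outside the copy of $G$ can be expanded into a walk in $H$ of no larger weight, in time $O(k)$ per resulting hop.

*Proof.* Put $\mu=55\alpha/\epsilon$, $r_i=g\lambda\mu^i$ and $R_i=r_{i+1}/5$. In both versions $p\log\mu=O(\log^{1/2}n\,\log\log n)$. Hence $\mu^p\le g$ and $r_p\le g^2\lambda$.

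A *level-$i$ region* with center $z$ consists of $X=\mathrm{ball}(z,2R_i)$ and an *inner set* $\mathrm{ball}(z,2r_i)$. Both are fixed when the region is created. A site $u$ of the inner set satisfies $\mathrm{ball}(u,R_i)\subseteq X$ from then on.

The region runs cores with parameters $X$ and $r_i$. Each running core $K$ has labels $\ell_K$ on $X$ of depth $r_{i+1}$. A site $u$ is *served* if, for some $i$, it lies in the inner set of a level-$i$ region having a running core $K$ with $\ell_K(u)\le3r_i$.

While some site $u$ is unserved, do the following.

1. Find the least $i\ge0$ with $|\mathrm{ball}(u,r_{i+1})|\le g^{i+1}$. Then $i<p$ and $|\mathrm{ball}(u,r_i)|\ge g^i$.
2. Choose a level-$i$ region whose inner set contains $u$. If there is none, create one centered at $u$.
3. In that region, start a core on $B=\mathrm{ball}(u,r_i)$. It serves $u$.

In step 3 we have $|B|\ge g^i\ge|X|/g$. Moreover, $B$ is disjoint from the region's running cores, since otherwise Lemma 5(1) would show that $u$ was served. By Lemma 7, each region starts at most $g^{34}$ cores.

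We claim that each site lies in at most $g$ regions of level $i$. Consider the balls $\mathrm{ball}(z,r_i)$ of these regions, each taken at creation. They have at least $g^i$ sites each. They are pairwise disjoint, since otherwise a later center would lie in an earlier inner set.

Suppose several regions share a site, and let $z_1$ be the earliest center. Distances only grow. So, when the first region was created, all these balls lay within distance $4R_i+r_i\le r_{i+1}$ of $z_1$. At that time $|\mathrm{ball}(z_1,r_{i+1})|\le g^{i+1}$, which proves the claim.

Step 1 takes time $|X|g^{O(1)}$ by truncated Dijkstra, and is charged to the new core. The time bound follows.

Now define $H'$, with unit $q'=\epsilon g\lambda$. Besides the copy of $G$, it has a hub for each running core $K$. If $K$ has level $i$, this hub is joined to each $v\in X$ with $\ell_K(v)\le r_{i+1}$. The weight is $\ell_K(v)+\alpha r_i$, rounded up to a multiple of $q'$.

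The number of changes at a site is at most $4+pg\cdot g^{34}(g/\epsilon+3)\le g^{37}$, proving (E1). Lemma 5(2) and (C1) give (E2) and the expansion of hops.

For (E3), let $K$ serve $u$ at level $i$, and take $R=R_i$. If $d(u,v)\le R_i$, then
$$\ell_K(v)\le4r_i+\gamma^+d(u,v)\le r_{i+1}.$$
So the hop through $K$ exists. Its weight is at most
$$\gamma^+d(u,v)+(9+2\alpha)r_i\le\gamma^+d(u,v)+\epsilon R_i.\qquad∎$$

Put $r=2D\lceil p\log p\rceil$. Choose $j$ with $g^{j+1}\le r<g^{j+2}$; then $0\le j<p$. Starting from $G$, apply Lemma 8 $j$ times. This gives a $(g^j,g^{j+1},1+3\epsilon j)$-emulator $H$, which we use below.

### The cover

We maintain a tree of *clusters*. A cluster has a fixed set $X$ of sites and a shrinking *active* set $U$, initially $X$. The root contains all sites. A cluster runs cores with parameters $X$ and $r$, each with labels on $X$ of depth $6r$.

Every $v\in U$ must store a running core $K$ of the cluster with $\ell_K(v)\le3r$. If there is none, let $B_i=\mathrm{ball}_U(v,2iD)$. Take the least $i\ge1$ for which one of the following applies.

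- **(a)** $|B_i|\ge|X|/g$. Start a core on $B_i$.
- **(b)** Case (a) fails and $|B_i|^{1+1/p}\le|B_{i-1}|\,|X|^{1/p}$. Create a child cluster on $B_i$, and remove $B_{i-1}$ from $U$.

Write $z_i=\log(|X|/|B_i|)$. If neither case applies at $i$, then $\log g<z_i<z_{i-1}/(1+1/p)$. Since $z_0\le p\log g$, some case applies by $i=\lceil p\log p\rceil$.

Thus $B_i$ has radius at most $r$ around $v$. By Lemma 5(1), it is disjoint from the cluster's running cores. So Lemma 7 bounds the number of cores in each cluster.

The sets removed from $U$ are disjoint. Hence the children $X'$ of $X$ satisfy $\sum|X'|^{1+1/p}\le|X|^{1+1/p}$. Each child has fewer than $|X|/g$ sites, so the tree has depth at most $p$. The total size of all clusters is therefore at most $(p+1)gn$.

Each ball computation is charged to the core or child that it creates. The total time is $n\tau g^{O(1)}=n^{1+O(1/k)}$.

Each site $x$ has a *home* cluster whose active set contains $\mathrm{ball}(x,D)$. Initially this is the root. In case (b), a site $x$ with its home here moves to the child if $d_U(v,x)\le(2i-1)D$. If it moves, its ball lies in $B_i$. Otherwise its ball avoids $B_{i-1}$. So the invariant is preserved.

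For a query $(x,y)$, let $K$ be the core stored by $x$ in its home $X$. Answer near exactly when $y\in X$ and $\ell_K(y)\le6r$. With a static dictionary for $X$, this takes constant time.

If $d(x,y)\le D$, then $d_X(x,y)\le D$, so $\ell_K(y)\le3r+2D+r\le6r$. Conversely, a near pair is joined by a walk in $H$ of weight at most $(9+\alpha)r$. Hence $\sigma=O(\alpha p\log p)$, as claimed.

To report the walk, expand it through the at most $p$ emulators. The number of hops never decreases, so the time is $O(kp)=O(k^3)$ per final hop. ∎

## 5. Robust cores from a matching game

The game is played on a set $B$ of $N\le g^p$ vertices, with an unweighted multigraph $W$ that is initially empty. Put $b=g^k$ in the deterministic version and $b=1$ in the randomized version.

The adversary deletes edges of $W$ in batches. At the start and after each batch, the player takes a turn, in which it may delete edges and make *calls*.

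A call lists at most $b$ pairs $(A_j,A_j')$ with $|A_j|=|A_j'|$, all sets being disjoint. The adversary inserts a matching between each $A_j$ and $A_j'$. It may leave at most $2\zeta N$ vertices of $\bigcup_jA_j$ unmatched. The player must keep $|E(W)|\le g^2N$, however its calls are answered.

The player maintains *seeds*. These are subsets of $B$ that can be created, shrunk and discarded. At the end of each turn:

- any two vertices in the same seed must be within distance $\delta$ in $W$;
- the union of the seeds must contain more than $\zeta N$ vertices.

A strategy has *cost* $\tau'$ if, against $Ng^{O(1)}$ adversarial deletions, it makes $g^{O(1)}$ calls, creates $bg^{O(1)}$ seeds, and takes time $\tau'N$.

**Lemma 9.** A strategy with diameter $\delta$ and cost $\tau'$ gives (C1)–(C3) for $|B|=N$, with $\alpha=36+10\delta$ and $\tau=\tau'+bg^{O(1)}$.

*Proof.* We play the adversary. Each edge of $W$ stores a simple path in $H[X]$ between its ends, of weight at most $10r$. We delete the edge when an edge of its path is deleted or made heavier.

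**Answering calls.** Each site $v\in X$ has a capacity $\kappa(v)$, initially 1. It is *saturated* if $\kappa(v)$ stored paths contain it.

A call is answered in passes. A pass treats each $j$ in turn. It repeatedly matches an unmatched site of $A_j$ to an unmatched site of $A_j'$, along a path of weight at most $10r$ with no saturated site, until no such path exists. One Even–Shiloach tree per $j$ does this, so a pass takes time $Nbg^{O(1)}$.

If more than $2\zeta N$ sites of $\bigcup_jA_j$ remain unmatched, double the capacity of every saturated site and make another pass.

**Maintaining $K$.** Each seed $C$ has labels $\ell_C$ on $X$ of depth $18r$. It *qualifies* if more than $N/2$ sites of $B$ have label at most $9r$. Keep one qualifying seed as the *leader*, replacing it only when it is discarded or ceases to qualify. Start with $K=B$. After each turn, remove from $K$ all sites whose leader label exceeds $18r$.

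Stop if no seed qualifies, if $|K|<N/2$, or if the time budget $\tau N$ is used up. Then (C3) is immediate. For (C1), join each of the two sites to the leader, and connect the two resulting sites by at most $\delta$ stored paths.

**Proof of (C2).** Suppose that at time $t^*$ some $z\in B$ has $d_X(z,v)\le2r$ for all but at most $\zeta N$ sites $v\in B$. Call these nearby sites *good*. We show that up to and including time $t^*$, no good site leaves $K$ and the procedure does not stop. This implies (C2). It also shows that $K=B$ initially.

For each good $v$, fix a path $\pi_v$ to $z$ of weight at most $2r$ in $G[X]$ at time $t^*$. This path exists at all earlier times.

A doubling *hits* $v$ if some waypoint of $\pi_v$ is saturated at that moment. There are at most $4r/q+2$ waypoints, and capacities never exceed $2g^2N$. So each good site is hit $g^{O(1)}$ times.

At a doubling, $A_j$ and $A_j'$ cannot both contain an unmatched good site that is not hit. Otherwise Lemma 4 would join these two sites through $z$, with weight at most $2(4r+\Lambda)\le10r$ and no saturated site. That walk was also available when the pass finished with $j$, a contradiction.

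Both sides have equally many unmatched sites. So more than $2\zeta N$ sites are hit or not good, and hence more than $\zeta N$ are hit. It follows that there are only $g^{O(1)}$ doublings.

A doubling increases the total capacity by at most the total number of sites on stored paths, which is $Ng^{O(1)}$. Hence $\sum_v\kappa(v)\le Ng^{O(1)}$ throughout. A change at $v$ destroys at most $\kappa(v)$ paths. By (E1), we make only $Ng^{O(1)}$ deletions, with an exponent independent of the strategy.

The cost bounds of the strategy therefore apply. Passes and labels take time $Nbg^{O(1)}$, so the budget is not exhausted.

Finally, some seed contains a good site. Good sites are within $d_X$-distance $4r$ of each other. By Lemma 5(1), they all have label at most $9r$ for that seed, so it qualifies.

For *any* qualifying seed, some good site has label at most $9r$. Hence all good sites have label at most $18r$. So good sites stay in $K$, and $|K|\ge N/2$. ∎

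## 6. The deterministic strategy

The next bound appears, up to constants, as Theorem 1.3 of [BHHT25]. We include its short counting proof.

**Lemma 10.** Let a graph on $\nu\le g^p$ vertices be a union of matchings $M_1,M_2,\dots$. Suppose the ends of each edge of $M_i$ are at distance greater than $2p$ in $M_1\cup\dots\cup M_{i-1}$. Then the graph has at most $pg\nu$ edges.

*Proof.* Call a walk *increasing* if it has $p$ edges and their matching indices strictly increase.

Suppose two distinct increasing walks have the same start and end. Remove their common final edges. Their last edges are now distinct and share a vertex, so one has a larger index than every other remaining edge. Those other edges join its ends by a walk of length less than $2p$, a contradiction. Thus there are at most $\nu^2$ increasing walks.

Put a hiker on each vertex. Process the matchings in order, swapping the hikers across each edge. With $e$ edges, the hikers take $2e$ steps. So an increasing walk exists whenever $e\ge p\nu/2$. Repeatedly deleting an edge of such a walk shows that there are at least $e-p\nu/2$ of them.

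If $e\ge p\nu$, keep each edge independently with probability $x=p\nu/e$. Taking expectations gives $x^p\nu^2\ge p\nu/2\ge\nu$. Hence $1/x\le g$. ∎

**Lemma 11.** In a graph with $\nu\le g^p$ vertices and at most $pg\nu$ edges, one can find in time $\nu g^{O(1)}$ either

1. more than $\nu/(3g)$ vertices with pairwise distances at most $8p^2$; or
2. two sets of equal size, at least $\nu/(3g)$, at distance greater than $2p$.

*Proof.* The *volume* of a set is the sum of $1+\deg v$ over its vertices, using the initial degrees. All vertices start unmarked.

Pick an unmarked vertex, and let $O_i$ be its ball of radius $2pi$ in the remaining graph. Take the least $i\ge0$ for which both the volume and the number of unmarked vertices grow by a factor at most $g$ from $O_i$ to $O_{i+1}$. The total volume is less than $g^{p+2}$ and $\nu\le g^p$, so $i\le2p$.

Record the unmarked vertices of $O_i$ as a *piece*. Mark $O_{i+1}$, delete $O_i$, and repeat until all vertices are marked. The work is charged to the deleted volume.

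The pieces have diameter at most $8p^2$ and total size at least $\nu/g$. Consider a path of length at most $2p$ between recorded vertices, and the first deleted ball $O_i$ that meets it. The whole path lies in $O_{i+1}$, so neither end is recorded later. Neither end was recorded earlier, by the choice of $O_i$. Thus distinct pieces are more than $2p$ apart.

If some piece has more than $\nu/(3g)$ vertices, return it. Otherwise split the pieces greedily into two families, each of total size at least $\nu/(3g)$. Trim their unions to equal size. ∎

**Lemma 12.** For $0\le i\le k$ and $|B|\le b^i$, properties (C1)–(C3) hold deterministically with $\alpha_i=(100p^2)^i$ and $\tau_i=bg^{O(i+1)}$.

*Proof.* If $i=0$, then $B$ is a single site; keep $K=B$ forever. For $i\ge1$ we give a strategy for the game.

Partition $B$ into at most $b$ groups of size at most $b^{i-1}$. All edges of $W$ will lie within groups. Let $W_j$ be the graph on group $j$, and let $\nu_j$ be its number of vertices.

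To *examine* a group, apply Lemma 11 to $W_j$.

- In outcome 2, store the two sets and call the group *idle*.
- In outcome 1, recursively start a core on the pendant sites of the returned set, in the subdivision of $W_j$. Use that subdivision as its own $(1,1,1)$-emulator, all its sites as $X$, and radius $r_0=9p^2$. This core is a seed. When it stops, examine the group again.

Initially examine every group. Whenever the idle groups contain at least $N/2$ vertices, make a call with their stored pairs. Then discard all seeds and examine every group again.

Inserted matchings join vertices at distance greater than $2p$, and deletions preserve the hypothesis of Lemma 10. So $|E(W_j)|\le pg\nu_j$ at all times.

The recursive instances are therefore valid. They have at most $(1+pg)\nu_j$ sites, and their starting sets have more than $\nu_j/(3g)$ sites and diameter at most $16p^2+2\le2r_0$.

At the end of a turn, the non-idle groups contain more than $N/2$ vertices. By (C1), the seeds cover more than $N/(12g)>\zeta N$ vertices. Their diameter is at most $\delta=9p^2\alpha_{i-1}$.

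Each call inserts at least $N/(6g)-2\zeta N\ge N/(12g)$ edges, and the player deletes none. So against $Ng^{O(1)}$ deletions there are only $g^{O(1)}$ calls.

Between calls, distances in $W_j$ only grow. By (C2), during the life of each core that stops, at least $\zeta\nu_j^2/(9g^2)$ pairs pass distance $2r_0$. Hence each group starts $g^{O(1)}$ cores between consecutive calls.

The strategy thus has cost $g^{O(1)}\tau_{i-1}$. Lemma 9 gives
$$\alpha\le36+90p^2\alpha_{i-1}\le\alpha_i,\qquad \tau_i\le g^{O(1)}(\tau_{i-1}+b).\qquad∎$$

Since $b^k=g^p$, taking $i=k$ gives the deterministic bounds of Proposition 6.

To report a walk, follow parent pointers from both sites to the leader. Query the leader's recursive core, convert its answer into a walk in $W$, and substitute the stored paths.

A recursive answer with $h$ hops gives at least $h/2$ edges of $W$. Each stored path has at least one hop. Below the top level it joins two pendant sites, so it has at least two hops. Every intermediate answer therefore has at most twice as many hops as the final one. The time is $O(k)$ per hop.

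This completes the proof of Theorem 1.

## 7. The randomized strategy

If $N<g^4$, use all singletons as seeds. Assume from now on that $N\ge g^4$.

A *block matrix* is defined by a partition of $B$: it moves each vertex to a uniformly random vertex of its part. It is symmetric and doubly stochastic. It can be applied to a vector with $O(N)$ arithmetic operations. Our parts have size 1 or $g^4/2$, so exact arithmetic needs only $\mathrm{poly}(p)\log g$ bits per number.

We write $P(u,Y)=\sum_{y\in Y}P(u,y)$.

### 7.1 Testing a random walk

**Lemma 13.** Let $P$ be a product of at most $16p$ block matrices, and let $U\subseteq B$ with $|U|\ge N/2$. In time $Ng^{O(1)}$, with failure probability $e^{-\Omega(g)}$, one can find one of the following.

- **(a)** Sets $A\subseteq U$ and $Y\subseteq B$ with $|A|\ge N/g^4$ and $|Y|\le N/g$, such that $P(u,Y)\ge1/2$ for all $u\in A$.
- **(b)** An integer $t<20p$ and sets $Z\subseteq S\subseteq B$ with $|Z|\ge N/(4g^4)$, such that $Q=P^t(P^t)^{\top}$ has the following property. For every $x\in Z$, at least two thirds of the $x'\in S$ satisfy $Q(x,x')\ge g^{-12}/N$.

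*Proof.* Let $V_0,V_1,\dots$ be the Markov chain with matrix $P$ and uniform start. Put $\xi_t=P^t(V_0,V_t)$. Since the columns of $P$ sum to one,
$$\mathbb E\frac{\xi_{t+1}}{\xi_t}\le\frac1N\sum_{x,u,y}P(u,y)P^{t+1}(x,y)=1.$$
Since a distribution on $N$ points has entropy at most $\ln N$,
$$\sum_{t<20p}\mathbb E\ln\frac{\xi_t}{\xi_{t+1}}=\mathbb E\ln\frac1{\xi_{20p}}\le p\ln g.$$
Now use $\max(\ln z,0)\le\ln z+1/z$. For some $t<20p$,
$$\mathbb E\max\Big(\ln\frac{\xi_t}{\xi_{t+1}},\,0\Big)\le\frac{\ln g}{20}+1\le\frac{\ln g}{10}.$$
Fix this $t$. Markov's inequality gives $\Pr[\xi_{t+1}<\xi_t/g]\le1/10$.

Call a pair $(x,u)$ *slow* if
$$P\big(u,\{y:P^{t+1}(x,y)\ge P^t(x,u)/g\}\big)\ge\tfrac12.$$
Then $(V_0,V_t)$ is slow with probability at least $4/5$.

**Case 1: $\Pr[\xi_t\ge g^3/N]\ge9/10$.** The vertex $V_t$ is uniform. So with probability at least $1/5$, the pair $(V_0,V_t)$ is slow, $V_t\in U$, and $\xi_t\ge g^3/N$.

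Split the values of $\xi_t$ into at most $\log N$ dyadic ranges. For some $\theta=2^ig^3/N\le1$ with $i\ge0$, the set
$$\Pi=\{(x,u)\text{ slow}:u\in U,\ \theta\le P^t(x,u)<2\theta\}$$
has size at least $N/(10\theta\log N)$. Each $u$ is the second coordinate of $d_u\le1/\theta$ of these pairs.

*Experiment 1.* Sample $s=\theta N/g^3=2^i$ independent uniform starting vertices. From each, run $\lfloor g^2/\theta\rfloor$ walks of $t+1$ steps. Let $Y$ be the set of endpoints, so $|Y|\le N/g$. Compute $A=\{u\in U:P(u,Y)\ge1/2\}$, and accept if $|A|\ge N/g^4$.

An accepted output is always valid. Except with probability $N^2e^{-g/2}$, the set $Y$ contains every $y$ with $P^{t+1}(x,y)\ge\theta/g$ for some sampled $x$. In that event, $A$ contains every $u$ that has a sampled partner in $\Pi$.

Since $sd_u/N\le1$, a vertex $u$ has a sampled partner with probability at least $sd_u/(2N)$. The expected number of such vertices is at least
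$$\frac{s|\Pi|}{2N}\ge\frac{N}{20g^3\log N}\ge\frac{3N}{g^4}.$$
This number never exceeds $N$, so the experiment accepts with probability at least $g^{-4}$.

**Case 2: $\Pr[\xi_t<g^3/N]>1/10$.** Let $\Gamma=\{(x,y):P^t(x,y)\ge1/(20N)\}$. We have $\Pr[\xi_t<1/(20N)]\le1/20$. Hence
$$|\Gamma|\ge N^2/(20g^3)\ge N^2/g^4.$$

We use dependent random choice (see [FS11]). Call $(x,x')$ *weak* if $Q(x,x')<g^{-12}/N$. Each common $\Gamma$-neighbor contributes at least $1/(400N^2)$ to $Q(x,x')$. So a weak pair has at most $400N/g^{12}$ common neighbors.

Choose $y_0$ uniformly, and put $S=\{x:(x,y_0)\in\Gamma\}$. Let $w$ be the number of weak pairs in $S\times S$. Then
$$\mathbb E\big[|S|^2-10w\big]\ge\frac{N^2}{g^8}-\frac{4000N^2}{g^{12}}\ge\frac{N^2}{2g^8}.$$
So with probability at least $g^{-8}/4$, we have $|S|^2-10w\ge N^2/(4g^8)$. In that event $|S|\ge N/(2g^4)$, and at least half of the $x\in S$ are weak with at most a fifth of $S$.

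*Experiment 2.* Choose $y_0$ and compute $S$. Sample $g$ independent uniform elements $x'\in S$, and compute the columns $Q(\cdot,x')$. Let $Z$ consist of the $x\in S$ that are weak with at most a quarter of the samples. Accept if $|Z|\ge N/(4g^4)$.

By Hoeffding's inequality, the following holds except with probability $Ne^{-\Omega(g)}$. The set $Z$ contains every $x\in S$ that is weak with at most a fifth of $S$, and none that is weak with more than a third. So, for every $t$ and in either case, the probability of accepting an invalid output is $e^{-\Omega(g)}$. In Case 2, the experiment accepts with probability at least $g^{-8}/8$.

The algorithm runs both experiments $g^9$ times for every possible $t$ and $\theta$, and returns any accepted output. Each experiment takes time $Ng^{O(1)}$. ∎

### 7.2 Building a robust graph

The strategy works in phases. A phase begins by deleting all edges of $W$. After each call, the player completes the returned matching to a perfect one, using *fake* edges that are not in $W$. Let $W_0$ consist of all real and fake edges of the phase. Put $h=1280p^2$.

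**Lemma 14.** With at most $8pg^4$ calls and time $Ng^{O(1)}$, the player can construct $W_0$ and sets $Z\subseteq S$, failing with probability $e^{-\Omega(g)}$. The graph has at most $8pN$ edges, of which at most $N/(2g^{25})$ are fake. Moreover, $|Z|\ge N/(4g^4)$ and the following holds.

**(R)** If $A\subseteq Z$ and $F\subseteq E(W_0)$ satisfy $|A|>g^{17}|F|$, then some $x\in A$ is within distance $h$ in $W_0-F$ of more than half of $S$.

*Proof.* Start with $P$ equal to the identity. Put $J=g^4/2$ and $a=\lfloor N/g^4\rfloor$, so that $N/4\le Ja\le N/2$.

A *round* applies Lemma 13 up to $J$ times, each time letting $U$ be the set of vertices not yet chosen in this round. If outcome (b) occurs, the construction ends. Otherwise, trimming each output, we obtain disjoint sets $A_1,\dots,A_J$ of size $a$, with associated sets $Y_1,\dots,Y_J$.

Make a call on $(A_1,A_j)$ for each $j\ge2$. The completed matchings form $a$ stars, each containing one vertex of every $A_j$. Let $M$ be the block matrix whose parts are these stars and the remaining singletons. Replace $P$ by $MP$.

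Let $\Phi(P)\in[0,p\log g]$ be the average Shannon entropy of the rows of $P$. Choose a uniform star $T$ and an independent uniform index $I\in\{1,\dots,J\}$. Let $V$ be the result of one $P$-step from the vertex of $T$ in $A_I$. Multiplication by $M$ averages the rows within each star, so in terms of mutual information,
$$\Phi(MP)-\Phi(P)=\frac{Ja}{N}\,\mathrm I(I;V\mid T)\ge\frac14\,\mathrm I(I;V).$$
The inequality uses the independence of $I$ and $T$.

The event $V\in Y_I$ has probability at least $1/2$. Each value of $V$ has probability at most $1/(Ja)\le4/N$. So under the product of the marginals of $I$ and $V$, the event has probability at most $4/g$. The data-processing inequality for relative entropy gives
$$\mathrm I(I;V)\ge\tfrac12\log(g/4)-1\ge\tfrac14\log g.$$

Thus at most $16p$ rounds are completed. This bounds the calls and the edges. The number of fake edges is at most $8pg^4\cdot2\zeta N\le N/(2g^{25})$.

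Take $Z,S,Q$ from the final outcome (b). The matrix $Q$ is a product of at most $640p^2$ block matrices. Realize each step by at most two edges of $W_0$, through the center of its star. This gives random walks with at most $h$ edges.

Start one such walk at every vertex. By double stochasticity, the expected number of walks at any vertex after any step is one. A step uses a star edge only if it starts or ends at that edge's leaf. So each edge is used at most $h$ times in expectation.

Suppose no $x\in A$ satisfies the conclusion of (R). Then each $x\in A$ has at least $|S|/6$ vertices $x'$ with $Q(x,x')\ge g^{-12}/N$ that its walk can reach only by using $F$. So its walk uses $F$ with probability at least $g^{-16}/24$. Hence $|A|\le24hg^{16}|F|\le g^{17}|F|$. ∎

### 7.3 Pruning

Call an edge of $W_0$ *missing* if it is fake or has been deleted. Let $f$ be the number of missing edges.

**Lemma 15.** Assume the conclusions of Lemma 14. As long as $f\le N/g^{25}$, one can deterministically maintain a shrinking subset of $Z$ with more than $\zeta N$ vertices and diameter at most $(4p+2)h$ in $W$. The total time is $Ng^{O(1)}$.

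*Proof.* We maintain shrinking sets $Z=Z_0\supseteq Z_1\supseteq\dots\supseteq Z_{p+1}$, initially all equal. The output is $Z_{p+1}$.

An edge is *blocked* if it is missing, or if it has been used by $g^{19}$ of the placements described below. Let $W'\subseteq W$ consist of the unblocked edges. When an edge becomes blocked, each of its ends receives $g^{18}$ free *tokens* of each rank $1,\dots,p+1$. That end is the *owner* of these tokens.

Apply the following rule as long as possible.

> If the owner of a free token of rank $i$ has a path of at most $h$ edges in $W'$ to some $v\in Z_i$, *place* the token on $v$ and store the path. Remove $v$ from $Z_i,\dots,Z_{p+1}$. Any token previously on $v$ becomes free.

When the adversary deletes an edge, every token whose stored path uses it becomes free. Blocking an edge through overuse frees no token.

Thus stored paths always lie in $W$, and each vertex holds at most one token. A placed token of rank $i$ sits in $Z_{i-1}\setminus Z_i$. In particular, a token can displace only a token of higher rank.

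**Size.** At any moment, let $s$ be the number of placements so far, and let $w$ be the number of overused edges. Then $w\le sh/g^{19}$.

At most $2(p+1)g^{18}(f+w)$ tokens have been created. Deletions have freed tokens at most $g^{19}f$ times. Each token so created or freed starts a chain of at most $p+1$ placements, because ranks increase along the chain. Therefore
$$s\le(p+1)\big[2(p+1)g^{18}(f+w)+g^{19}f\big]\le\frac s2+\frac{g^{20}f}2.$$
So $s\le g^{20}f\le N/g^5$, and
$$|Z_{p+1}|\ge\frac N{4g^4}-\frac N{g^5}>\zeta N.$$

**Time.** Keep an Even–Shiloach tree of depth $h$ from each $Z_i$ in $W'$. Both $Z_i$ and $W'$ only shrink. So a free token that cannot be placed never needs to be considered again. The total time is $Ng^{O(1)}$.

**Diameter.** Fix $v\in Z_{p+1}$, and put $A_{p+1}=\{v\}$. Suppose that, for some $i\ge1$, we have a set $A_i\subseteq Z_i$ with $|A_i|\ge g^{p+1-i}$, all within distance $2h(p+1-i)$ of $v$ in $W$.

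Let $F$ be the set of blocked edges with an end within distance $h$ of $A_i$ in $W'$. Every path of at most $h$ edges from $A_i$ in $W_0-F$ lies in $W'$, since its first blocked edge would belong to $F$.

- If $|A_i|>g^{17}|F|$, then (R) shows that $v$ is within distance $(2p+1)h$ in $W$ of more than half of $S$.
- Otherwise, each edge of $F$ has an end within distance $h$ of $A_i\subseteq Z_i$ in $W'$. Since the rule cannot be applied, all rank-$i$ tokens of that end are placed. They occupy at least $g^{18}|F|\ge g|A_i|$ distinct vertices of $Z_{i-1}$, each within distance $2h$ of $A_i$ in $W$. Take these vertices as $A_{i-1}$.

The second alternative cannot occur every time, since that would give $|A_0|\ge g^{p+1}>N$. So every $v\in Z_{p+1}$ is within distance $(2p+1)h$ of a majority of $S$. Any two majorities intersect, which gives the diameter bound. ∎

### 7.4 Completing the proof

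The player uses $Z_{p+1}$ as its only seed. It begins a new phase when $f$ exceeds $N/g^{25}$. By the bound on fake edges, each completed phase contains more than $N/(2g^{25})$ adversarial deletions. So there are $g^{O(1)}$ phases against $Ng^{O(1)}$ deletions.

The strategy has cost $g^{O(1)}$ and diameter $\delta=(4p+2)h=O(p^3)$. Lemma 9 now gives the randomized bounds of Proposition 6.

Randomness is used only in Lemma 13. Each invocation draws fresh bits after its input is fixed. Its failure probability is therefore $e^{-\Omega(g)}=n^{-\omega(1)}$, conditioned on the entire past. Property (R) holds for all sets $A$ and $F$ at once, so it is unaffected by what the adversary learns afterwards.

There are only polynomially many invocations up to the first failure. A union bound gives the probability claims in Propositions 6 and 3, and completes the proof of Theorem 2. ∎

## References

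- [BGS21] A. Bernstein, M. Probst Gutenberg, T. Saranurak. Deterministic decremental SSSP and approximate min-cost flow in almost-linear time. FOCS 2021. arXiv:2101.07149.
- [BHHT25] G. Bodwin, B. Haeupler, D. E. Hershkowitz, Z. Tan. Simple length-constrained expander decompositions. arXiv:2510.10227.
- [CGL+20] J. Chuzhoy, Y. Gao, J. Li, D. Nanongkai, R. Peng, T. Saranurak. A deterministic algorithm for balanced cut with applications to dynamic connectivity, flows, and beyond. FOCS 2020. arXiv:1910.08025.
- [Che18] S. Chechik. Near-optimal approximate decremental all pairs shortest paths. FOCS 2018.
- [Chu21] J. Chuzhoy. Decremental all-pairs shortest paths in deterministic near-linear time. STOC 2021. arXiv:2109.05621.
- [Chu23] J. Chuzhoy. A distanced matching game, decremental APSP in expanders, and faster deterministic algorithms for graph cut problems. SODA 2023. arXiv:2211.10556.
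- [CZ23] J. Chuzhoy, R. Zhang. A new deterministic algorithm for fully dynamic all-pairs shortest paths. STOC 2023.
- [ES81] S. Even, Y. Shiloach. An on-line edge-deletion problem. J. ACM 28, 1981.
- [FS11] J. Fox, B. Sudakov. Dependent random choice. Random Structures & Algorithms 38, 2011.
- [HHG25] B. Haeupler, J. Hübotter, M. Ghaffari. A cut-matching game for constant-hop expanders. SODA 2025. arXiv:2211.11726.
- [HHT23] B. Haeupler, D. E. Hershkowitz, Z. Tan. Parallel greedy spanners. arXiv:2304.08892.
- [HKN16] M. Henzinger, S. Krinninger, D. Nanongkai. Dynamic approximate all-pairs shortest paths: breaking the $O(mn)$ barrier and derandomization. SIAM J. Comput. 45, 2016.
- [HLRS26] B. Haeupler, Y. Long, A. Roeyskoe, T. Saranurak. A constant-approximation distance labeling scheme under polynomially many edge failures. arXiv:2604.01829.
- [HLS24] B. Haeupler, Y. Long, T. Saranurak. Dynamic deterministic constant-approximate distance oracles with $n^\epsilon$ worst-case update time. FOCS 2024. arXiv:2402.18541.
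- [HMP01] T. Hagerup, P. B. Miltersen, R. Pagh. Deterministic dictionaries. J. Algorithms 41, 2001.
- [KKOV07] R. Khandekar, S. Khot, L. Orecchia, N. Vishnoi. On a cut-matching game for the sparsest cut problem. Technical Report UCB/EECS-2007-177.
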